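\documentclass[a4paper,oneside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Pq}{\mathrm P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathcal E}
\DeclareMathOperator{\up}{up}
\DeclareMathOperator{\dn}{down}

\title{Exact near-critical exponents for planar percolation\\ in a strongly disordered layered medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study site percolation on the triangular lattice when parallel layers are independently declared supercritical or subcritical. For sufficiently strong disorder we prove that the critical exponents are
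$\beta=\frac{3-\sqrt5}2$, $\xi_1=\frac{3-\sqrt5}4$ and $\nu=2$.
These are the values predicted by D.~S.~Fisher's strong-disorder renormalization group, and they satisfy Kesten's relation $\beta=\xi_1\nu$. The proof uses neither conformal invariance nor an exact solution. It rests on a deterministic result stating that, in any layered medium, crossing probabilities are governed by an almost additive potential. In the random medium, this potential converges to a Brownian motion.
\end{abstract}

\section{Introduction}

We work on the triangular lattice with sites $(i,t)$, where $i\in\ZZ$ and $t\in\ZZ+i/2$. The neighbours of $(i,t)$ are $(i,t\pm1)$ and $(i\pm1,t\pm\frac12)$. We call $i$ the \emph{column} of the site and $t$ its \emph{height}.

Fix $p\in(\frac12,1)$ and an integer $\ell\ge1$. The $k$-th \emph{layer} consists of the columns $k\ell,\dots,(k+1)\ell-1$. Let $\omega=(\omega_k)_{k\in\ZZ}$ be i.i.d.\ signs with mean $\delta$. Given $\omega$, sites are open independently, those of layer $k$ with probability $p$ if $\omega_k=+1$ and $1-p$ if $\omega_k=-1$. Write $\Pq_\omega$ for this conditional law and $\PP_\delta$ for the joint law of the signs and the sites. The parameter driving the phase transition is $\delta$, and the model is self-dual at $\delta=0$. Let $\{0\leftrightarrow\pm n\}$ be the event that an open path joins the origin to column $n$ or $-n$, and set
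\[
\theta_n(\delta):=\PP_\delta[0\leftrightarrow\pm n],\qquad \theta(\delta):=\lim_{n\to\infty}\theta_n(\delta).
\]
The exponents $\xi_1$, $\beta$ and $\nu$ are defined, when they exist, by $\theta_n(0)=n^{-\xi_1+o(1)}$, by $\theta(\delta)=\delta^{\beta+o(1)}$ as $\delta\searrow0$, and by the requirement that $\theta_n(\delta)$ decays exponentially at rate $|\delta|^{\nu+o(1)}$ as $\delta\nearrow0$.

For homogeneous planar percolation, Kesten \cite{Kes87} proved the scaling relation
\begin{equation}\label{eq:kesten}
\beta=\xi_1\nu .
\end{equation}
Duminil-Copin, Manolescu and Tassion \cite{DMT21} reproved it by comparing crossing probabilities across scales, with dependent models in view. The known extensions to dependent models, such as \cite{HTZ10,DM22}, rely on box-crossing estimates and on decay of correlations. The known values of planar exponents come from conformal invariance or from exact solvability; see for instance \cite{SW01,CDH26}.

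The model above is the percolation analogue of the McCoy--Wu Ising model \cite{MW68}. Its correlations do not decay along the layers, and it is expected to behave very differently from the homogeneous model. Using the decimation procedure of Ma, Dasgupta and Hu \cite{MDH79}, Fisher \cite{Fis92,Fis95} argued that the critical McCoy--Wu model is governed by an \emph{infinite-randomness fixed point}. There, a horizontal distance $n$ corresponds to a vertical distance $\exp(\text{const}\cdot\sqrt n)$ with a random constant, and the exponents involve the golden ratio. Senthil and Majumdar \cite{SM96} predicted the same exponents for Potts models, and Juh\'asz and Igl\'oi \cite{JI02} for percolation.

We prove these predictions for percolation when the disorder is strong. Let $\pi(p,\ell)$ be the probability that, in a layer with parameter $p$, a given site of the first column is joined to the last column by a closed path inside the layer. Our standing assumption is
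\begin{equation}\label{eq:S}
\pi(p,\ell)\le\exp\big[-C_*\log^2(2\ell)\big],\tag{S}
\end{equation}
where $C_*$ is a large absolute constant. It holds for $\ell=1$ when $p$ is close enough to $1$. By exponential decay in the subcritical phase \cite{Kes82}, it also holds for \emph{every} $p>\frac12$ when $\ell$ is large enough.

\begin{theorem}[Near-critical exponents]\label{thm:near}
Assume \eqref{eq:S}. Then $\theta(\delta)>0$ if and only if $\delta>0$, and
\[
\theta(\delta)=\delta^{\frac{3-\sqrt5}{2}+o(1)}\qquad\text{as }\delta\searrow0 .
\]
Moreover, there exist $c,C>0$ such that for every $\delta\in[-\frac12,0)$,
\[
c\delta^2\le\liminf_{n\to\infty}-\tfrac1n\log\theta_n(\delta)\le\limsup_{n\to\infty}-\tfrac1n\log\theta_n(\delta)\le C\delta^2,
\]
whereas $-\frac1n\log\Pq_\omega[0\leftrightarrow\pm n]$ converges almost surely to a constant in $[c|\delta|,C|\delta|]$.
\end{theorem}

Thus the averaged correlation length has exponent $\nu=2$, and the typical one has exponent~$1$. The value of $\beta$ comes from the following result at criticality, which also shows that \eqref{eq:kesten} holds.

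\begin{theorem}[One-arm exponent]\label{thm:arm}
Assume \eqref{eq:S}. Then $\theta_n(0)=n^{-\frac{3-\sqrt5}{4}+o(1)}$ as $n\to\infty$.
\end{theorem}

Both theorems rest on a description of the critical crossing probabilities. For an interval $I$ of columns, let $T(I)$ be the smallest integer $t\ge1$ such that $I\times[0,t)$ is crossed horizontally by a closed path with $\Pq_\omega$-probability at least $\frac12$. This is the typical height that open paths can travel inside $I$. Define $T^\star(I)$ in the same way with the colours exchanged, and put
\[
a(I):=\log T(I),\qquad b(I):=\log T^\star(I).
\]
For a continuous function $S$, write $\up(I):=\sup\{S_y-S_x:x\le y\text{ in }I\}$ and $\dn(I):=\sup\{S_x-S_y:x\le y\text{ in }I\}$. We identify a real interval with the set of columns that it contains.

\begin{theorem}[Brownian scaling limit]\label{thm:BM}
Assume \eqref{eq:S} and let $\delta=0$. As $n\to\infty$, the process $n^{-1/2}(a(nI),b(nI))$, indexed by the intervals $I\subset[-1,1]$, converges in law for the uniform norm to $(\up(I),\dn(I))$, where $S$ is a two-sided Brownian motion with positive variance.
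\end{theorem}

Earlier rigorous work on layered percolation concerns the existence and location of a phase transition and the decay of connectivities; see \cite{CK91,Hof05,DHKS18,HSST23}. Lower bounds of the form $\nu\ge2$ go back to \cite{CCFS86}. Fisher's picture has been confirmed in models that come with an explicit random walk potential, such as Sinai's diffusion \cite{Che05} and the random field Ising chain \cite{CGH24}. Products of random matrices have been used to analyse the McCoy--Wu free energy \cite{CGG19}. We are not aware of an earlier proof of the exponents above for a percolation model.

The difficulty is that percolation comes with no such potential. Each decimation step is accurate only up to a multiplicative error, and a region of width $n$ requires about $n$ steps. On the logarithmic scale, the accumulated error could then be much larger than the signal $\sqrt n$. Our main contribution, Proposition~\ref{prop:pot}, avoids this accumulation by defining a potential directly from the true quantities $a$ and $b$. The last step, from Brownian motion to the golden ratio, is not new: it is due to Fisher \cite{Fis95} and to Le Doussal, Monthus and Fisher \cite{LMF99}, and was made rigorous by Cheliotis \cite{Che05}.

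The theorems are expected to hold without \eqref{eq:S}, and we do not prove this. The assumption is needed to show that the variance and the drift of the potential do not vanish. We also use the independence of sites given $\omega$, so the Ising and Potts models are not covered.

\paragraph{Organization of the paper}
Section~\ref{sec:arm} proves Theorem~\ref{thm:arm} assuming a quantitative form of Theorem~\ref{thm:BM}. Section~\ref{sec:BM} deduces the latter from the deterministic Proposition~\ref{prop:pot}, which is proved in Section~\ref{sec:pot}. Section~\ref{sec:near} contains the proof of Theorem~\ref{thm:near}. The Brownian computation is included in the appendix for completeness.

\paragraph{Some general notation}
A \emph{window} of length $t$ in $I$ is a set $I\times[s,s+t)$. It has an open vertical crossing if and only if it has no closed horizontal crossing. Stacking independent windows shows that, for every integer $t\ge1$ and every window of length $t$ in $I$,
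\begin{equation}\label{eq:basic}
\begin{aligned}
\Pq_\omega[\text{open vertical crossing}]&\le2^{-\lfloor t/T(I)\rfloor},\\
\Pq_\omega[\text{closed horizontal crossing}]&\le 2t/T(I).
\end{aligned}
\end{equation}
For the second bound, note that when $t<T(I)$, at least $T(I)/2t$ such windows fit in one of length $T(I)-1$. Every statement about $a$ and $b$ has a \emph{dual} version, obtained by exchanging the colours.

The functions $a$ and $b$ increase with $I$. We set $R(I):=\max\{a(I),b(I)\}$ and $a(\emptyset)=b(\emptyset)=0$. The union of adjacent intervals, listed from left to right, is written $IJ$, $IKJ$, and so on. The measure $\Pq_\omega$ is invariant under vertical translations and under the reflections $t\mapsto j-t$ with $j\in\ZZ$. Both $\Pq_\omega$ and $\PP_\delta$ satisfy the FKG inequality, since the configuration is an increasing function of independent variables. Integer parts are omitted when they play no role.

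\section{Proof of Theorem~\ref{thm:arm}}\label{sec:arm}

In this section $\delta=0$, and constants may depend on $p$ and $\ell$. We use two propositions. The first one implies Theorem~\ref{thm:BM}, by taking $m=\sqrt n$.

\begin{proposition}\label{prop:BM}
There exist $\sigma>0$ and constants $(C_r)_{r\ge1}$ with the following property. For every $m\ge1$, one can couple $\omega$ with a two-sided Brownian motion $S$ of variance $\sigma^2$, with $S_0=0$, so that for all $n\ge m^2$ and $r\ge1$,
\[
\Big\|\sup_{I\subset[-n,n]}\big(|a(I)-\up(I)|+|b(I)-\dn(I)|\big)\Big\|_{L^r}\le C_r\,m^{-1/50}\sqrt n .
\]
\end{proposition}

The second one concerns $S$ alone. For $\Gamma\ge0$, let $\rho^+(\Gamma)$ be the smallest $x\ge0$ with $\dn([0,x])=\Gamma$, and let $\rho^-(\Gamma)$ be the largest $x\le0$ with $\dn([x,0])=\Gamma$. Set
\[
J_\Gamma:=[\rho^-(\Gamma),\rho^+(\Gamma)],\qquad M^+(\Gamma):=\max_{[0,\rho^+(\Gamma)]}S,\qquad M^-(\Gamma):=-\min_{[\rho^-(\Gamma),0]}S,
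\]
and $Y:=M^++M^-$. The function $Y$ is nondecreasing and left-continuous. Informally, $Y(\Gamma)>\Gamma$ means that open paths near the origin outlive the closed paths of height $e^\Gamma$ on either side. From now on, $\beta:=\frac{3-\sqrt5}2$.

\begin{proposition}\label{prop:pers}
There exist $c,C>0$ such that for $|\lambda-1|\le\frac14$ and $0<\Gamma'\le\Gamma''$,
\[
c\Big(\frac{\Gamma'}{\Gamma''}\Big)^{\beta+C|\lambda-1|}\le\PP\big[Y(\Gamma)>\lambda\Gamma\text{ for all }\Gamma\in[\Gamma',\Gamma'']\big]\le C\Big(\frac{\Gamma'}{\Gamma''}\Big)^{\beta-C|\lambda-1|}.
\]
\end{proposition}

We also need a way to build circuits. For $s\le t$, let $\mathcal A(k,s,t)$ be the event that $[-2k,2k]\times[s,2s)$ and $[-2k,2k]\times[-2s,-s)$ have open horizontal crossings, and that $[k,2k]\times[-3t,3t)$ and $[-2k,-k]\times[-3t,3t)$ have open vertical crossings. This event produces an open circuit around the origin. The circuits produced by $\mathcal A(k,s,t)$ and $\mathcal A(2k,t,u)$ belong to the same cluster.

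With probability independent of $k$, the function $S$ stays within $\sqrt k/10$ of $x\mapsto3x/\sqrt k$ on $[-2k,2k]$. Hence Proposition~\ref{prop:BM} and \eqref{eq:basic} give $c>0$ such that, for all large $k$,
\begin{equation}\label{eq:circ}
\PP_0\big[\mathcal A(k,e^{\sqrt k},e^{\sqrt{2k}})\big]\ge c .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:arm}]
Fix a small $\eps>0$, put $\kappa:=\eps/200$, and take $n$ large. Use the coupling of Proposition~\ref{prop:BM} with $m=n^\eps$. Write $W_\Gamma:=[-\Gamma^2\log^2n,\Gamma^2\log^2n]$. Let $\mathcal G$ be the event that $\up([-n,n])\le n^{1/2+\eps}$ and that, for every $\Gamma\in[n^\eps,n]$,
\begin{itemize}
\item[(G1)] $J_\Gamma\subset W_\Gamma$;
\item[(G2)] $S$ oscillates by less than $\eps\Gamma/4$ on every subinterval of $W_\Gamma$ of length $\Gamma^2/\log^2n$;
\item[(G3)] $|a(I)-\up(I)|+|b(I)-\dn(I)|\le\Gamma n^{-2\kappa}$ for every $I\subset W_\Gamma$.
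\end{itemize}
Standard Brownian estimates, Markov's inequality with $r$ large, and a union bound over dyadic values of $\Gamma$ give $\PP[\mathcal G^c]\le1/n$.

The following observation is used for both bounds. Let $x\le0\le y$, and write $\gamma_x:=\dn([x,0])$ and $\gamma_y:=\dn([0,y])$. Since $x\le\rho^-(\gamma_x)$ and $y\ge\rho^+(\gamma_y)$,
\begin{equation}\label{eq:obs}
S_x\le\gamma_x-M^-(\gamma_x)\qquad\text{and}\qquad S_y\ge M^+(\gamma_y)-\gamma_y .
\end{equation}

\emph{Lower bound.} Suppose that $\mathcal G$ occurs and that $Y(\Gamma)>(1+\eps)\Gamma$ for all $\Gamma\in[n^{\eps/2},n^{1/2+2\eps}]$. For such $\Gamma$ we have $\up(J_\Gamma)\ge Y(\Gamma)>(1+\eps)\Gamma$. For $x\le0\le y$ in $J_\Gamma$ and $\gamma:=\min\{\gamma_x,\gamma_y\}$, \eqref{eq:obs} gives
\[
S_x-S_y\le\Gamma+\gamma-Y(\gamma)\le\Gamma+n^{\eps/2}.
\]
Therefore $\dn(J_\Gamma)\le\Gamma+n^{\eps/2}$.

Let $\Gamma_k:=n^\eps(1+\eps/4)^k$ and $t_k:=\exp(\Gamma_{k+1})$. Consider all $k\ge0$ up to the first one with $\Gamma_k\ge n^{1/2+\eps}$. By (G3) and \eqref{eq:basic}, with $\Pq_\omega$-probability at least $\frac12$, every window $J_{\Gamma_k}\times[0,t_k)$ has an open horizontal crossing and every window $J_{\Gamma_k}\times[0,t_{k+1})$ has an open vertical crossing. The $k$-th vertical crossing meets the $k$-th and $(k+1)$-th horizontal ones. The last interval is not contained in $[-n,n]$, since $S$ rises by more than $n^{1/2+\eps}$ on it. So $W_{\Gamma_0}\times[0,t_0)$ is connected to column $n$ or $-n$. By Proposition~\ref{prop:pers}, this increasing event has $\PP_0$-probability at least $n^{-\beta/2-C\eps}$.

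Now intersect it with the events in \eqref{eq:circ} for all powers of two $k$ between a large constant and $2n^{3\eps}$, and with the event that a large fixed box around the origin is open. The last circuit surrounds $W_{\Gamma_0}\times[0,t_0)$, so $0\leftrightarrow\pm n$ occurs. The FKG inequality gives $\theta_n(0)\ge n^{-\beta/2-C'\eps}$, with $C'$ independent of $\eps$.

\emph{Upper bound.} Suppose that $\mathcal G$ occurs and that $Y(\Gamma)\le(1-\eps)\Gamma$ for some $\Gamma\in[n^\eps,n^{1/2-\eps}]$. We show that $\Pq_\omega[0\leftrightarrow\pm n]\le1/n$. Together with Proposition~\ref{prop:pers}, this gives $\theta_n(0)\le n^{-\beta/2+C\eps}$ and concludes the proof.

The function $d(\gamma):=\gamma-Y(\gamma)$ vanishes at $0$, increases at rate at most $1$, and satisfies $d(\Gamma)\ge\eps\Gamma$. Put $\mu:=\Gamma n^{-\kappa}$. For $0\le k\le\eps n^\kappa/2$, let $g_k\le\Gamma$ be the first point at which $d$ reaches $\eps\Gamma/2+k\mu$. Then $g_0\ge\eps\Gamma/2$ and $g_{k+1}\ge g_k+\mu$. We have
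\begin{equation}\label{eq:record}
\up(J_{g_k})\le g_k .
\end{equation}
Indeed, if $0\le y\le y'$ are in $J_{g_k}$, then by \eqref{eq:obs}
\[
S_{y'}-S_y\le M^+(g_k)-M^+(\gamma_y)+\gamma_y\le g_k-d(g_k)+d(\gamma_y)\le g_k .
\]
The case of two nonpositive points is symmetric, and a rise across $0$ is at most $Y(g_k)\le g_k$.

We claim that $\up(J_{g_k})\le g_k-\mu$ for some $k$. Otherwise \eqref{eq:record} gives $\up(J_{g_{k+1}})>g_k\ge\up(J_{g_k})$ for every $k$. A pair $y\le y'$ realising $\up(J_{g_{k+1}})$ then has a point outside $J_{g_k}$, say $y'>\rho:=\rho^+(g_k)$. Let $z$ be a point of $[0,\rho]$ at which $S=M^+(g_k)$.
\begin{itemize}
\item If $y\ge\rho$, the whole rise takes place in $[\rho,y']$.
\item If $z\le y<\rho$, then $S_\rho\le S_y$, so $S_{y'}-S_\rho>g_k$.
\item If $y<z$, then $S_{y'}\ge S_z$ by maximality, so $S_{y'}-S_\rho\ge g_k$.
\end{itemize}
In each case $S$ oscillates by at least $\eps\Gamma/2$ on $[\rho,y']$. By (G2), $J_{g_{k+1}}$ is longer than $J_{g_k}$ by at least $\Gamma^2/\log^2n$. As $k$ takes about $\eps n^\kappa/2$ values, this contradicts (G1).

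Let $g=g_k$ be given by the claim. By (G3), $a(J_g)\le g-\frac9{10}\mu$, while the parts of $J_g$ strictly to the left and strictly to the right of $0$ both have $b\ge g-\frac1{10}\mu$. Take $t:=e^{g-\mu/2}$. By \eqref{eq:basic}, with probability at least $1-Ce^{-2\mu/5}$, both parts have closed vertical crossings between heights $-2t$ and $2t$, and $J_g\times[t,2t)$ and $J_g\times[-2t,-t)$ have closed horizontal crossings. These form a closed circuit around the origin within the columns of $J_\Gamma\subset(-n,n)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:BM}}\label{sec:BM}

The next two statements are deterministic. They hold when the sites of each column $i$ are open with an \emph{arbitrary} probability $p_i\in(0,1)$. Both are proved in Section~\ref{sec:pot}. For an interval $L$ with at most $n\ge2$ columns, put
\[
\err:=C_0\big(\log^2n+\log(2+R(L))\big),
\]
where $C_0$ is a large absolute constant.

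\begin{lemma}\label{lem:sub}
For adjacent intervals $I$ and $J$,
\begin{equation}\label{eq:sub}
a(IJ)\le a(I)+a(J)+\log40 .
\end{equation}
For disjoint intervals $I,J$ contained in an interval $W\subset L$,
\begin{equation}\label{eq:super}
a(W)\ge a(I)+a(J)-b(W)-\err .
\end{equation}
\end{lemma}

\begin{proposition}[Existence of a potential]\label{prop:pot}
One can assign to every interval $I$ a number $X(I)$ that depends only on the sequence $(p_i)_{i\in I}$, changes sign when each $p_i$ is replaced by $1-p_i$, and satisfies
\begin{equation}\label{eq:Xtriv}
-b(I)\le X(I)\le a(I),\qquad |X(I)-a(I)+b(I)|\le\min\{a(I),b(I)\},
\end{equation}
in such a way that the following holds. Let $\Delta(L)$ be the maximum of
\[
|X(IJ)-X(I)-X(J)|,\qquad a(I)-\max_{U\subset I}X(U),\qquad b(I)+\min_{U\subset I}X(U)
\]
over adjacent, possibly empty, intervals $I,J\subset L$. If $h\ge0$, $N\ge1$, and $L$ contains at most $N$ disjoint intervals with $R>h$, then for an absolute constant $C$,
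\begin{equation}\label{eq:pot}
\Delta(L)\le C(h+N^2\err).
\end{equation}
\end{proposition}

The point of \eqref{eq:pot} is that $h$ is not multiplied by $N$. Everything that happens below level $h$ is absorbed in the definition of $X$.

We return to the random medium. Let $H$ be the value of $a$ for a layer with sign $+$. A union bound and \eqref{eq:S} give $H\ge C_*\log^2(2\ell)-\log2$. The same layer has $b\le\log(2\ell)$, because a rhombus is crossed with probability at least $\frac12$.

\emph{In this section, $a$, $b$, $R$, $X$, $\Delta$ and $\err$ are measured in units of $H$, and lengths are measured in layers.} The integers $k,m,n$ are powers of two, $L_n$ is the union of the layers $0,\dots,n-1$, and a \emph{block} is a dyadic interval of layers. We take $|\delta|\le\frac12$ and $r\ge4$, and write $\|\cdot\|_r$ for the norm of $L^r(\PP_\delta)$. Constants depend only on $r$.

By \eqref{eq:sub}, $R(L_n)\le2n$. Hence $\err\le\eps_*\log^2(2n)$ for $L=L_n$, where $\eps_*\le1$ tends to $0$ as $C_*\to\infty$. Cut $L_n$ into $N$ intervals, and let $h$ be the largest of their values of $R$. An interval with $R>h$ must straddle a cut, so
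\begin{equation}\label{eq:pieces}
\Delta(L_n)\le C\big(h+\eps_*N^2\log^2(2n)\big).
\end{equation}

For a block $B$ with halves $B'$ and $B''$, put $Z(B):=X(B)-X(B')-X(B'')$. For $m\le n$,
\begin{equation}\label{eq:tele}
X(L_n)=\sum_{|B|=m}X(B)+\sum_{m<k\le n}\ \sum_{|B|=k}Z(B),
\end{equation}
where $B$ ranges over the blocks in $L_n$. Each sum over blocks of a given length has i.i.d.\ terms, which are centred when $\delta=0$. Also, every interval $I\subset L_n$ is the union of at most two blocks of each length and of at most two pieces of layers. Summing over these blocks,
\begin{equation}\label{eq:chain}
\Big|X(I)-\sum_BX(B)\Big|\le2+C\log(2n)\,\Delta(L_n).
\end{equation}

We first bound the fluctuations from above. Put $w_n:=\sqrt n+|\delta|n$.

\begin{lemma}\label{lem:mom}
For all $n$, we have $\|R(L_n)\|_r\le Cw_n$ and $\|\Delta(L_n)\|_r\le Cn^{-1/40}w_n$. For $n\ge2$, we have $|\EE_\delta Z(L_n)|\le C|\delta|n^{39/40}$.
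\end{lemma}

\begin{proof}
We run the argument first for $\delta=0$, and then for general $\delta$. Let
\[
Q=Q_n:=1+\max_{k\le n}\|R(L_k)\|_r/w_k .
\]
For $k\le n$, apply \eqref{eq:pieces} to $L_k$ cut into $N$ equal blocks, with $N$ within a factor $2$ of $k^{1/10}$. Then $\|h\|_r\le N^{1/r}Qw_{k/N}\le N^{-1/4}Qw_k$, whence
\begin{equation}\label{eq:DQ}
\|Z(L_k)\|_r\le\|\Delta(L_k)\|_r\le CQk^{-1/40}w_k .
\end{equation}

Next, $|\EE_\delta Z(L_k)|\le CQ|\delta|k^{39/40}$. For $\delta=0$ the mean vanishes, and for $k\ge\delta^{-2}$ the bound follows from \eqref{eq:DQ}. For $k<\delta^{-2}$, the density of $\PP_\delta$ with respect to $\PP_0$ on $k$ layers has variance $(1+\delta^2)^k-1\le C\delta^2k$. The bound then follows from the Cauchy--Schwarz inequality and the lemma for $\delta=0$.

A sum of $j$ i.i.d.\ centred variables has $L^r$ norm at most $C\sqrt j$ times that of one term. Thus \eqref{eq:tele} and \eqref{eq:DQ} give, for $m\le k\le n$,
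\begin{equation}\label{eq:fluct}
\|X(L_k)-\EE_\delta X(L_k)\|_r\le C\sqrt{mk}+CQ\big(m^{-1/40}\sqrt k+|\delta|k^{39/40}\big).
\end{equation}
Coupling the signs under $\PP_\delta$ and $\PP_0$ gives $|\EE_\delta X(L_m)|\le C|\delta|m^2$. Adding the means in \eqref{eq:tele}, we find
\[
\|X(L_k)\|_r\le C(m+Qm^{-1/40})w_k .
\]
This bound is trivial for $k<m$.

By \eqref{eq:chain} and the definition of $\Delta$,
\[
R(L_n)\le2+2\sum_{k\le n}\max_{|B|=k}|X(B)|+C\log(2n)\Delta(L_n).
\]
The maximum has norm at most $(n/k)^{1/4}\|X(L_k)\|_r$, and $w_k\le(k/n)^{1/2}w_n$. Hence $\|R(L_n)\|_r\le C(m+Qm^{-1/50})w_n$ for $n\ge m$. This also holds trivially for $n<m$. Since $Q_n$ increases with $n$, we obtain $Q_n\le Cm+Cm^{-1/50}Q_n$. Taking $m$ to be a large constant shows that $Q_n$ is bounded.
\end{proof}

The next lemma is the place where the disorder has to be strong.

\begin{lemma}\label{lem:nondeg}
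If $C_*$ is large enough, there exist $s\in[\frac12,2]$, and $v=v(\delta)$ between $\delta/2$ and $2\delta$, such that
\[
\Big|\,n^{-1/2}\,\EE_0[X(L_n)^2]^{1/2}-s\Big|\le Cn^{-1/40},\qquad |\EE_\delta X(L_n)-vn|\le C|\delta|n^{39/40}.
\]
Moreover, $\EE_\delta X(L_n)/n$ lies between $\delta/2$ and $2\delta$ for every $n$.
\end{lemma}

\begin{proof}
When passing from $k/2$ to $k$, the quantity $k^{-1/2}\EE_0[X(L_k)^2]^{1/2}$ changes by at most $k^{-1/2}\EE_0[Z(L_k)^2]^{1/2}$. For $\delta\ne0$, the quantity $\EE_\delta X(L_k)/(\delta k)$ changes by $\EE_\delta Z(L_k)/(\delta k)$. By Lemma~\ref{lem:mom}, and by coupling the signs, both changes are bounded by
\[
C\min\Big\{k^{-1/40},\ \sup_\omega\Delta(L_k)\Big\}.
\]
This gives convergence at the stated rates. For $k=1$, both quantities are within $C\eps_*$ of $1$ by \eqref{eq:Xtriv}. It remains to show that, for fixed $k$, $\sup_\omega\Delta(L_k)$ tends to $0$ as $C_*\to\infty$, uniformly over $(p,\ell)$ satisfying \eqref{eq:S}.

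Fix a large integer $j$. If $\ell\le j$, apply \eqref{eq:pot} with $h=0$ and $N=jk$. If $\ell>j$, a layer contains $j$ disjoint intervals of $\lfloor\ell/j\rfloor$ columns, all with the same values of $a$ and $b$. Iterating \eqref{eq:super} or its dual shows that they have $R\le1/j+C\eps_*$. A layer is covered by $2j$ such intervals, so \eqref{eq:pieces} applies with $N\le2jk$. In both cases,
\[
\Delta(L_k)\le C/j+C\eps_*j^2k^2\log^2(2k).
\]
Choose $j$ large, and then $C_*$ large.
\end{proof}

We record a consequence for later use. Combine \eqref{eq:fluct} for $m=1$ with Lemmas~\ref{lem:mom} and~\ref{lem:nondeg}, and sum over block lengths using \eqref{eq:chain} as above. This gives
\begin{equation}\label{eq:LLN}
\Big\|\Delta(L_n)+\max_{I\subset L_n}\big|X(I)-v|I|\big|\Big\|_r\le C\big(\sqrt n+|\delta|n^{49/50}\big).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:BM}]
Let $\delta=0$. Up to changing the constants, we may assume that $m$ and $n\ge m^2$ are powers of two counting layers. For a union $I$ of blocks of length $m$, let $X_m(I)$ be the sum of $X$ over these blocks. By \eqref{eq:tele} and Lemma~\ref{lem:mom}, $\|X(L_k)-X_m(L_k)\|_r\le Cm^{-1/40}\sqrt k$ for $k\ge m$. Summing over block lengths with \eqref{eq:chain},
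\[
\Big\|\max_I|X(I)-X_m(I)|\Big\|_r\le Cm^{-1/50}\sqrt n,
\]
where $I$ ranges over such intervals in $[-n,n)$.

Rounding the ends of an arbitrary interval to multiples of $m$ changes $X$ by at most $2\max_{|B|=m}R(B)+2\Delta([-n,n))$. By Lemma~\ref{lem:mom}, this has norm at most $C(n/m)^{1/4}\sqrt m+Cn^{-1/40}\sqrt n$, which obeys the same bound.

The variables $X(B)/\sqrt m$ with $|B|=m$ are i.i.d.\ and centred, and each of their moments is bounded uniformly in $m$. The Skorokhod embedding \cite{RY99} couples their partial sums, in both directions, with a Brownian motion of the same variance. The maximal error over $j$ steps has $L^r$ norm at most $Cj^{1/3}$. With $j=n/m$, this contributes at most $Cm^{-1/6}\sqrt n$. Changing the variance to $s^2$ costs $Cm^{-1/40}\sqrt n$ by Lemma~\ref{lem:nondeg}.

Thus $X(I)$ is approximated by the increment of a Brownian motion over $I$, uniformly in $I$ and with the required precision. Finally, $a(I)$ and $b(I)$ are within $\Delta$ of $\max_{U\subset I}X(U)$ and $-\min_{U\subset I}X(U)$. In the original units, $\sigma=sH/\sqrt\ell$.
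\end{proof}

\section{Proof of Proposition~\ref{prop:pot}}\label{sec:pot}

In this section the parameters $p_i$ are arbitrary, $\Pq$ is the corresponding product measure, and we use the original units. All intervals lie in $L$, which has at most $n$ columns, and constants are absolute. We begin with the two inequalities stated earlier.

\begin{proof}[Proof of Lemma~\ref{lem:sub}]
For \eqref{eq:sub}, assume by symmetry that $T(I)\ge T(J)$. By a union bound and translation invariance, any site in the first column of $J$ starts a closed horizontal crossing of $J$ that stays within vertical distance $T(J)$, with probability at least $1/(2T(J))$. Apply this to a neighbour of the endpoint of a closed crossing of $I\times[0,T(I))$, using the independence of $I$ and $J$. A window of length $5T(I)$ in $IJ$ is then crossed with probability at least $1/(4T(J))$. By \eqref{eq:basic}, $T(IJ)\le40T(I)T(J)$.

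For \eqref{eq:super}, let $T:=T(W)$ and $\tau:=\lceil C(1+a(W))T^\star(W)\rceil$ with $C$ large. If $\tau\ge T$, then $T(I)T(J)\le\tau T$ and we are done. Otherwise, by the dual of \eqref{eq:basic} and a union bound, $W\times[0,T)$ contains a closed path of vertical extent larger than $\tau$ with probability at most $\frac14$. So with probability at least $\frac14$ it has a closed horizontal crossing of extent at most $\tau$. Some window of length $3\tau$ in $W$ is therefore crossed with probability at least $\tau/(8T)$. Such a crossing traverses both $I$ and $J$, so by independence and \eqref{eq:basic},
\[
\frac\tau{8T}\le\frac{6\tau}{T(I)}\cdot\frac{6\tau}{T(J)} .\qedhere
\]
\end{proof}

The main tool is the following notion. An \emph{arm of height $t$} from a site is a monochromatic path from this site to vertical distance at least $t$.

\begin{definition}[Bridges]
An interval $K$ is an \emph{open bridge at level $c$} if a given site in its first column has an open arm of height $e^c$ inside $K$ with probability at least $n^{-10}$, and the same holds for its last column. Closed bridges are defined dually.
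\end{definition}

A bridge at level $c$ is also a bridge at all lower levels. By \eqref{eq:basic},
\begin{equation}\label{eq:bridgea}
a(K)\ge c-\err\qquad\text{for every open bridge $K$ at level }c .
\end{equation}
We need three properties of bridges. The first is that they exist.

\begin{lemma}\label{lem:exist}
If $a(I)\ge\err$, then $I$ contains an open bridge $K$ at level $a(I)-\err$ with $b(K)\le a(I)+\err$.
\end{lemma}

\begin{proof}
Let $t:=T(I)-1$. The window $I\times[0,t)$ has an open vertical crossing with probability at least $\frac12$. So there is an interval $K\subset I$ for which the following event $\mathcal M$ has probability at least $1/(2n^2)$: the window $K\times[0,t)$ has an open vertical crossing, and this fails for every proper subinterval of $K$. On $\mathcal M$, the vertical crossing visits both extreme columns of $K$, so it contains a horizontal crossing. The dual of \eqref{eq:basic} gives $T^\star(K)\le4n^2t$.

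If $K$ is a single column, the bound on arms is immediate. Otherwise, let $K'$ be $K$ without its first column. On $\mathcal M$, the window $K'\times[0,t)$ has a closed horizontal crossing. Either the lowest such crossing starts at height at most $t/2$, or the highest one starts at height at least $t/2$. The two cases are treated in the same way, so assume that $\mathcal M$ and the first case occur together with probability at least $1/(4n^2)$.

Condition on the lowest crossing $\gamma$. This reveals only sites of $K'$ on or below $\gamma$. Let $x$ be a site of the window, in the first column of $K$, adjacent to the start of $\gamma$. The path $\{x\}\cup\gamma$ crosses $K\times[0,t)$ horizontally, so an open vertical crossing must pass through $x$. Its part from $x$ to the top uses only unrevealed sites. Hence the unconditional probability that $x$ has an open arm of height $t/2-2$ in $K$ is at least $1/(4n^2)$. The same argument applies to the last column.
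\end{proof}

The second property is a converse to the dual of \eqref{eq:super}. Together, the two inequalities are a rigorous form of the decimation rule of \cite{MDH79,Fis92}.

\begin{lemma}\label{lem:glue}
Let $K$ be an open bridge at level $c\ge1$ with $b(K)\le c$. For any intervals $I$ and $J$ adjacent to $K$, possibly empty,
\[
b(IKJ)-c\le(b(I)-c)_++(b(J)-c)_++\err .
\]
\end{lemma}

\begin{proof}
Let $t:=\lfloor e^c\rfloor$. We first show that two sites in the extreme columns of $K$, at vertical distance at most $2t$, are connected in $K$ with probability at least $n^{-C}$, by an open path staying within vertical distance $Ct$.

Suppose that the two sites are in the same column, at distance $2u\le2t$. Stop an arm from the lower site when it first reaches vertical distance $u$, which happens at a site or at the midpoint of an edge. By reflection symmetry, there is a point at the intermediate height where it stops with probability at least $n^{-11}/2$. Reflect this event through that height and apply the FKG inequality.

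Suppose next that the sites are in opposite columns, at vertical distance at most $\frac12$. Require an upward and a downward arm of height $t$ from each, and an open horizontal crossing of a window of length $t$ centred at their height. The crossing has probability at least $\frac12$, since $T^\star(K)\le t$. The FKG inequality gives the bound. The general case follows by combining the two cases.

Assume by symmetry that $T^\star(I)\ge T^\star(J)$, and let $\tau:=\max\{T^\star(I),t\}$. With probability at least $\frac12$, the window $I\times[0,\tau)$ has an open horizontal crossing. Consider $t$ consecutive sites in the first column of $J$, centred at the height of its endpoint. By a union bound, with probability at least $\frac14\min\{1,t/T^\star(J)\}$ one of them starts an open horizontal crossing of $J$ of vertical extent at most $T^\star(J)$. Given the configuration in $I$ and $J$, the two crossings are joined through $K$ with probability at least $n^{-C}$. If $I$ or $J$ is empty, omit the corresponding step.

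So a window of length $C\tau$ in $IKJ$ has an open horizontal crossing with probability at least $n^{-C'}\min\{1,t/T^\star(J)\}$. The dual of \eqref{eq:basic} concludes the proof.
\end{proof}

The third property says that an open arm cannot survive next to a closed bridge, unless the columns in between are able to carry it on their own.

\begin{lemma}\label{lem:sep}
Let $W=IDJ$, where $D$ is a closed bridge at level $c$. If a site in the first column of $W$ has an open arm of height $e^c$ in $W$ with probability at least $n^{-10}$, then $a(I)\ge c-\err$. The mirror statement holds for the last column and $J$.
\end{lemma}

\begin{proof}
Suppose that $a(I)<c-\err$. Let $\alpha(u)$ be the probability of an open arm of height $u$ in $W$ from a site of its first column. Let $\alpha^\star(u)$ be the probability of a closed arm of height $u$ in $D$ from a site of its first column. Both functions are nonincreasing, and are at least $n^{-10}$ for $u\le e^c$.

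Put $m:=n^{30}$ and $\eta:=10^{-3}$. There are at least $\err/\log m-1$ scales $u=T(I)m^k$, $k\ge0$, with $mu\le e^c$. At most $20\eta^{-1}\log n$ of them can violate
\[
\alpha(mu)\ge(1-\eta)\alpha(u)\qquad\text{and}\qquad\alpha^\star(mu)\ge(1-\eta)\alpha^\star(u).
\]
As $C_0$ is large, we may fix a scale $u$ at which both inequalities hold.

Divide the strip over $W$ into windows of length $10u$. An \emph{open trial} in such a window succeeds if the central site of the first column has an open arm of height $u$. A \emph{closed trial} succeeds if the central subwindow of length $u$ has a closed horizontal crossing of $I$, and if a prescribed neighbour in $D$ of the endpoint of the lowest such crossing has a closed arm of height $u$ in $D$. When $I$ is empty, use the central site instead. Call a success \emph{long} if the site in question also has an arm of height $mu$.

Trials in different windows are independent. If $q\ge n^{-10}/2$ is the success probability of a trial, then the probability of a success that is not long is at most $\eta q$. Hence a group of $\lceil10/q\rceil$ consecutive trials of one colour contains a long success with probability at least $1-e^{-10}-11\eta\ge0.98$.

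Stack $10n$ pairs, each made of an open group followed by a closed group. The stack has total length at most $4200\,n^{11}u\le mu/2$. With positive probability, more than $2n$ pairs have a long success in both groups. All the corresponding paths start in the first column of $W$ and leave the stack, and their colours alternate. By planarity, the open ones are pairwise disjoint until they leave. This is impossible, since the top and the bottom of the stack contain at most $2n$ sites in total.
\end{proof}

We can now define the potential. A \emph{chain at level $c>0$} in $I$ is a sequence of disjoint subintervals, ordered from left to right and labelled alternately $+$ and $-$, such that $a\ge c$ on those labelled $+$ and $b\ge c$ on those labelled $-$. Let $N_+(I,c)$ be the largest number of labels $+$ in such a chain, and $N_-(I,c)$ the largest number of labels $-$. Set
\[
X(I):=\int_0^\infty\big(N_+(I,c)-N_-(I,c)\big)\,dc .
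\]
The functions $N_\pm$ are nonincreasing in $c$ and differ by at most $1$. Also, $N_+(I,c)=0$ exactly when $c>a(I)$, and $N_-(I,c)=0$ exactly when $c>b(I)$. This gives \eqref{eq:Xtriv}, and the antisymmetry of $X$ is clear.

From now on, let $h$ and $N$ be as in Proposition~\ref{prop:pot}, so that $N_\pm(I,c)\le N$ for $c>h$. To prove additivity, we compare $N_+$ with
\[
A_c(I):=\max\sum_j\big(a(U_j)-c\big),
\]
where the maximum is over families of disjoint intervals $U_j\subset I$, including the empty family. This is the analogue of the upward truncated variation of a function \cite{Loc13}. For $c\ge h$, the maximum is attained by a family of at most $N$ intervals, all with $a>c$. In particular, $c\mapsto A_c(I)$ is $N$-Lipschitz on $[h,\infty)$.

\begin{claim}\label{claim:plateau}
Let $h+3\err\le c_1\le c_2$, and assume that $N_+(I,\cdot)$ is equal to a constant $k$ on $[c_1-2\err,c_2+2\err]$. Then
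\[
\big|A_{c_1}(I)-A_{c_2}(I)-k(c_2-c_1)\big|\le CN\err .
\]
\end{claim}

\begin{proof}
If $k=0$, all terms vanish. Otherwise, take a chain at level $c_2+2\err$ with $k$ labels $+$, which begins and ends with $+$. By Lemma~\ref{lem:exist}, its intervals labelled $-$ contain closed bridges $D_1,\dots,D_{k-1}$ at level $c_2+\err$. Write $I=J_1D_1J_2\cdots D_{k-1}J_k$. We have $a(J_i)\ge c_2$, and $b(D_i)\ge c_2$ by \eqref{eq:bridgea}. It suffices to show that, for $c\in[c_1,c_2]$,
\begin{equation}\label{eq:cells}
0\le A_c(I)-\sum_{i=1}^k\big(a(J_i)-c\big)\le CN\err .
\end{equation}
The first inequality is clear. We prove the second in three steps.

\emph{Step 1: $a(D_i)\le c_1$.} Otherwise $D_i$ contains an open bridge $K$ at level $c_1-\err$. By the dual of Lemma~\ref{lem:sep}, both parts of $D_i\setminus K$ have $b\ge c_1-2\err$. Replacing $D_i$ by these three intervals yields a chain at level $c_1-2\err$ with $k+1$ labels $+$, a contradiction.

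\emph{Step 2: $A_c(I)\le\sum_iA_c(J_i)+2N\err$.} By Step 1, the dual of Lemma~\ref{lem:glue} applies to each $D_i$ at level $c$. Given $U\subset I$, enlarge it so that it contains every $D_i$ that it meets, and remove these bridges one by one. This gives
\[
a(U)-c\le\sum_i\big(a(U\cap J_i)-c\big)_++\err\cdot\#\{i:D_i\cap U\ne\emptyset\}.
\]
Sum over an optimal family. There are at most $2N$ intersecting pairs $(U,D_i)$.

\emph{Step 3: $\sum_iA_c(J_i)\le\sum_i(a(J_i)-c)+3N\err$.} Let $U_1,\dots,U_m$ be an optimal family in $J_i$, with $a(U_j)>c$. If it is empty, there is nothing to prove for this $i$. By Lemma~\ref{lem:exist} and \eqref{eq:bridgea}, each $U_j$ contains an open bridge $K_j$ at level $c_1-\err$ with $a(K_j)\ge a(U_j)-2\err$. Let $W$ be the smallest interval containing all the $K_j$.

We have $b(W)\le c_1$. Indeed, otherwise $W$ contains a closed bridge at level $c_1-\err$. The extreme columns of $W$ are extreme columns of open bridges, so Lemma~\ref{lem:sep} shows that $a\ge c_1-2\err$ on both sides of the closed bridge. This again yields a chain with $k+1$ labels $+$.

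Applying \eqref{eq:super} $m-1$ times now gives
\[
a(J_i)\ge a(W)\ge\sum_ja(K_j)-(m-1)(c+\err).
\]
So $A_c(J_i)\le a(J_i)-c+3m\err$. The values of $m$ for the different $J_i$ add up to at most $N$, and \eqref{eq:cells} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pot}]
The function $N_+(I,\cdot)$ has at most $N$ jumps in $(h,\infty)$. The set of levels within $3\err$ of $h$ or of a jump has measure at most $CN\err$. Use the Lipschitz bound on this set, and Claim~\ref{claim:plateau} on each of the at most $N+1$ remaining intervals. We obtain
\[
\Big|A_h(I)-\int_h^\infty N_+(I,c)\,dc\Big|\le CN^2\err .
\]
With $A^\star_h$ denoting the dual quantity, it follows that $|X(I)-A_h(I)+A^\star_h(I)|\le h+CN^2\err$. At most one member of a disjoint family in $IJ$ meets both $I$ and $J$. Hence \eqref{eq:sub} gives
\[
0\le A_h(IJ)-A_h(I)-A_h(J)\le h+\log40,
\]
and the same holds for $A_h^\star$. This proves the required bound on $|X(IJ)-X(I)-X(J)|$.

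It remains to find $K\subset I$ with $X(K)\ge a(I)-C(h+N^2\err)$, since the statement for $b$ is dual. We may assume that $a(I)\ge h+5\err$. Let $K$ be the open bridge at level $u:=a(I)-\err$ given by Lemma~\ref{lem:exist}. For $c\in[h+3\err,u-\err]$,
\[
N_+(K,c-2\err)\ge N_-(K,c)+1 .
\]
If $N_-(K,c)=0$, this follows from \eqref{eq:bridgea}. Otherwise, take a chain realising $N_-(K,c)$ that begins and ends with $-$, and shrink its extreme members to closed bridges at level $c-\err$. By Lemma~\ref{lem:sep}, a label $+$ can then be added at both ends, at level $c-2\err$.

Integrate this inequality over $c$. Since $N_-(K,c)\le N$ for $c>h$, and $N_-(K,c)=0$ for $c>u+2\err$, we get
\[
\int_h^\infty\big(N_+(K,c)-N_-(K,c)\big)\,dc\ge u-h-CN\err .
\]
The levels below $h$ contribute at least $-h$ to $X(K)$, which concludes the proof.
\end{proof}

\section{Derivation of Theorem~\ref{thm:near} from Theorem~\ref{thm:arm}}\label{sec:near}

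Constants may again depend on $p$ and $\ell$. Let $\bar v:=vH/\ell$ be the drift per column in the original units. By Lemma~\ref{lem:nondeg}, $\bar v/\delta$ lies between two positive constants for $0<|\delta|\le\frac12$.

\begin{proof}[Proof of the statements on $\theta(\delta)$]
Theorem~\ref{thm:arm} and monotonicity give $\theta(\delta)=0$ for $\delta\le0$. Let $\delta\in(0,\frac12]$ and $n=\lceil\delta^{-2}\rceil$. The density of $\PP_\delta$ with respect to $\PP_0$ on the columns $[-n,n]$ is bounded in each $L^r(\PP_0)$, uniformly in $\delta$. By H\"older's inequality,
\[
\theta(\delta)\le\theta_n(\delta)\le C_r\,\theta_n(0)^{1-1/r}.
\]
Since $r$ is arbitrary, Theorem~\ref{thm:arm} gives $\theta(\delta)\le\delta^{\beta+o(1)}$.

Conversely, let $k\ge\delta^{-2}$. By \eqref{eq:LLN}, outside an event of probability $C(\delta^2k)^{-1/50}$, both $a([k,2k])$ and $a([-2k,-k])$ exceed $\bar vk/2$, and $b([-2k,2k])\le\bar vk/100$. By \eqref{eq:basic},
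\[
\PP_\delta\big[\mathcal A(k,e^{\bar vk/10},e^{\bar vk/5})\big]\ge1-C(\delta^2k)^{-1/50}.
\]
Let $k_1:=\lceil C_1\delta^{-2}\rceil$ with $C_1$ large. With probability at least $\frac12$, these events occur for all $k=2^jk_1$, $j\ge0$. There is then an open circuit around the origin, within the columns $[-2k_1,2k_1]$, that belongs to an infinite cluster. By the FKG inequality, monotonicity and Theorem~\ref{thm:arm},
\[
\theta(\delta)\ge\tfrac12\theta_{3k_1}(\delta)\ge\tfrac12\theta_{3k_1}(0)=\delta^{\beta+o(1)}.\qedhere
\]
\end{proof}

For the averaged correlation length we need exponential moments. In the next lemma we use the units and conventions of Section~\ref{sec:BM}.

\begin{lemma}\label{lem:exp}
There exist $c,C>0$ such that for $\delta\in[-\frac12,0)$ and $n\ge n_0(\delta)$,
\[
\PP_\delta\Big[a([-n,n))>\tfrac{|\delta|n}{20}\quad\text{or}\quad\min\{b([-n,0)),b([0,n))\}<\tfrac{|\delta|n}{6}\Big]\le Ce^{-c\delta^2n}.
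\]
\end{lemma}

\begin{proof}
We first show that, for all $s>0$ and all $n$,
\begin{equation}\label{eq:expR}
\log\EE_\delta e^{sR(L_n)}\le C\big(1+(s^2+s|\delta|)n\big).
\end{equation}
By Lemma~\ref{lem:mom}, there is $\lambda\le Cw_k$ with $\PP_\delta[a(L_k)\ge\lambda]\le\frac12$. Reveal the layers of $L_k$ from left to right, and start a new interval whenever the current one has $a\ge\lambda$. The number of intervals is dominated by a geometric variable. By \eqref{eq:sub}, $a(L_k)$ is at most $\lambda+3$ times this number. The same argument applies to $b$, so $\EE_\delta e^{sR(L_k)}\le C$ whenever $sw_k\le c$. For small $s$, take the largest such $k$, cut $L_n$ into blocks of length $k$, and use \eqref{eq:sub}. For $s$ bounded away from $0$, use $R(L_n)\le2n$. This proves \eqref{eq:expR}.

Next let $k\ge\delta^{-2}$ and $s\ge|\delta|$, so that $s^2k\ge1$. Apply \eqref{eq:pieces} to $L_k$ with $N$ equal blocks, where $N$ is within a factor $2$ of $k^{1/10}$. By Jensen's inequality and \eqref{eq:expR},
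\[
\log\EE_\delta e^{Csh}\le N^{-1/2}\log\big(N\,\EE_\delta e^{Cs\sqrt N\,R(L_{k/N})}\big)\le N^{-1/2}(\log N+C's^2k).
\]
Consequently,
\begin{equation}\label{eq:expD}
\log\EE_\delta e^{s\Delta(L_k)}\le Ck^{-1/30}s^2k .
\end{equation}

Use \eqref{eq:tele} with $m$ between $C_2\delta^{-2}$ and $2C_2\delta^{-2}$, where $C_2$ is large. For $k=2^jm$, \eqref{eq:expD} with $s=j^2|\delta|$ shows that $\sum_{|B|=k}Z(B)$ exceeds $|\delta|n/(100j^2)$ with probability at most $e^{-\delta^2n/200}$. The i.i.d.\ variables $|\delta|X(B)$ with $|B|=m$ have mean at most $-\delta^2m/2$ by Lemma~\ref{lem:nondeg}, and bounded exponential moments by \eqref{eq:expR}. Hence, for large $n$,
\[
\PP_\delta\big[X(L_n)>-|\delta|n/5\big]\le e^{-c\delta^2n}.
\]

Finally, cut $[-n,n)$ into $2N_0$ equal blocks, where $N_0$ is a large constant. By the last bound, \eqref{eq:expR} and \eqref{eq:expD}, the following holds outside an event of probability $Ce^{-c\delta^2n}$: every block has $X\le-|\delta|n/(5N_0)$ and $R\le|\delta|n/100$, and $\Delta([-n,n))\le|\delta|n/(1000N_0)$. In that case both halves have $b\ge-X\ge|\delta|n/6$. Every subinterval consists of whole blocks and at most two pieces of blocks, so $a([-n,n))\le|\delta|n/20$.
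\end{proof}

\begin{proof}[Proof of the statements on the decay rates]
We return to the original units and take $\delta\in[-\frac12,0)$. By \eqref{eq:basic}, the origin has an open arm of height $n^2T([-n,n])$ inside $[-n,n]$ with probability at most $C2^{-n^2}$. If it has no such arm, a connection to column $\pm n$ crosses $[0,n]$ or $[-n,0]$ inside a window of comparable length. Conversely, a union bound over starting sites bounds the connection probability from below. Thus
\begin{equation}\label{eq:quenched}
\tfrac12e^{-b([0,n])}\le\Pq_\omega[0\leftrightarrow\pm n]\le C2^{-n^2}+Cn^2e^{a([-n,n])-\min\{b([-n,0]),\,b([0,n])\}}.
\end{equation}

By \eqref{eq:LLN} and the Borel--Cantelli lemma along powers of two, almost surely $a([-n,n])=o(n)$, and both $b([0,n])$ and $b([-n,0])$ are equal to $|\bar v|n+o(n)$. So the quenched decay rate is $|\bar v|$.

By \eqref{eq:quenched} and Lemma~\ref{lem:exp}, $\theta_n(\delta)\le e^{-c\delta^2n}$ for large $n$. This holds first along a geometric sequence, and then for all large $n$ by monotonicity.

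For the opposite bound, take $k$ to be a multiple of $\ell$, large enough for \eqref{eq:circ} and of order $\delta^{-2}$. By the Cauchy--Schwarz inequality, the event in \eqref{eq:circ} has $\PP_\delta$-probability bounded below uniformly in $\delta$. Its horizontal translates by consecutive multiples of $2k$ produce circuits that belong to one cluster. Requiring in addition that a fixed box containing the first circuit is open, the FKG inequality gives $\theta_n(\delta)\ge c(\delta)e^{-Cn/k}$. This completes the proof of Theorem~\ref{thm:near}.
\end{proof}

\appendix
\section{Appendix}

For $\lambda=1$, the exponent in Proposition~\ref{prop:pers} and the eigenfunction below are those of \cite{Fis95,LMF99,Che05}.

\begin{proof}[Proof of Proposition~\ref{prop:pers}]
Record each excursion of $(S_x)_{x\ge0}$ below its running maximum by the pair $(m,\gamma)$, where $m$ is the value of the maximum and $\gamma$ is the depth of the excursion. By It\^o's theory \cite{RY99}, these pairs form a Poisson process of intensity $\gamma^{-2}\,dm\,d\gamma$. The variable $M^+(\Gamma)$ is the smallest $m$ among the pairs with $\gamma\ge\Gamma$. So it is exponential with mean $\Gamma$. As $\Gamma$ increases, it jumps at rate $d\Gamma/\Gamma$, by an independent exponential variable with mean $\Gamma$. The process $M^-$ is an independent copy.

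Hence $y_u:=e^{-u}Y(e^u)$ is a stationary Markov process with marginal density $ye^{-y}$. It follows $\dot y=-y$ between jumps, and jumps upward at rate $2$ by standard exponential variables. The stationary flux of jumps from $z$ to $y>z$ is $2ze^{-y}\,dz\,dy$. The time-reversed process therefore has generator
\[
\mathcal Lf(y)=yf'(y)+\int_0^y\big(f(z)-f(y)\big)\frac{2z}{y}\,dz ,
\]
and it can leave $(\lambda,\infty)$ only by a jump.

Let $\varphi:=\frac{1+\sqrt5}2$, so that $2-\varphi=\beta$ and $\varphi-1=\beta\varphi$. Set $f(y):=(1+\varphi(y-1))/y$ for $y>\lambda$, and $f(y):=0$ otherwise. For $|\lambda-1|\le\frac14$, the function $f$ lies between two positive constants on $(\lambda,\infty)$. A direct computation gives, for $y>\lambda$,
\[
\mathcal Lf(y)=\frac{\varphi-2+(1-\varphi)(y-1)}y+\frac2y\int_\lambda^1\big(1+\varphi(z-1)\big)\,dz=-\big(\beta+O(|\lambda-1|)\big)f(y).
\]
Apply Dynkin's formula to the reversed process killed on leaving $(\lambda,\infty)$. It shows that the stationary process stays above $\lambda$ during a time $u$ with probability $\exp[-(\beta+O(|\lambda-1|))u+O(1)]$. Take $u=\log(\Gamma''/\Gamma')$.
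\end{proof}

\end{document}
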